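\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\begin{document}

\bigbreak\centerline{\bf A Genus Inequality for Nonreduced Curves and}
\centerline{\bf Fujita's Very Ampleness Conjecture for}
\centerline{\bf Finite Base Loci and for One-Dimensional Fibers}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigbreak\noindent{\sc Abstract.} We prove Fujita's very ampleness
conjecture, in every dimension and with the conjectured bound, for
ample line bundles with finitely many base points, and more generally
for those whose sections cut out at least a pencil on every surface.
We also prove the relative form of the conjecture for morphisms with
one-dimensional fibers, in every characteristic and with no assumption
on sections. Both results come from a sharp inequality for the
arithmetic genus of a subscheme of a nonreduced curve, which we obtain
from the Frobenius morphism. The conjecture for an arbitrary ample
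line bundle is not settled here.

\bigbreak\centerline{\bf Table of Contents}

\medbreak\noindent\S1. Technique of Frobenius Pullback for Sheaves
Supported on Curves

\smallbreak\noindent\S2. A Genus Inequality for Nonreduced Curves

\smallbreak\noindent\S3. Reduction of Separation on a Curve to the
Genus Inequality

\smallbreak\noindent\S4. Extension of Sections from a Curve

\smallbreak\noindent\S5. Induction on the Length and Proof of the Main
Theorem

\smallbreak\noindent\S6. Remarks on the Hypotheses and on the
Remaining Case

\bigbreak Let $L$ be an ample line bundle on a complex projective
manifold $X$ of dimension $n$. Fujita's conjecture (see [Fujita 1987]
and [Lazarsfeld 2004, \S10.4]) predicts that $K_X+mL$ is free for
$m\geq n+1$ and very ample for $m\geq n+2$. Its relative form concerns
a projective morphism $X\to Y$, with $n$ replaced by the dimension of
the fiber. This paper is about very ampleness, for which we prove the
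following.

\bigbreak\noindent{\it Main Theorem.} Let $f:X\to Y$ be a projective
morphism of varieties over an algebraically closed field $k$, with $X$
smooth. Let $y\in Y$ be a closed point whose fiber $F$ has dimension
$d\geq1$, and let $L$ be a line bundle on $X$ which is ample on $F$.
Assume one of the following two conditions.
\begin{itemize}
\item[(a)] $d=1$.
\item[(b)] The characteristic of $k$ is zero, and for every integral
surface $S\subset F$ there are two elements of $(f_*L)_y$ whose
restrictions to $S$ are linearly independent over $k$.
\end{itemize}
Then $K_X+mL$ is very ample over a neighborhood of $y$ for every
$m\geq d+2$. More generally, for $\ell\geq1$ and $m\geq d+\ell$, it
separates every subscheme of $X$ of length $\ell$ which is supported
on $F$.

\bigbreak The hyperplane bundle of ${\mathbb P}^d$ shows that the
bounds are optimal. If the restrictions to a surface $S$ of the
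sections of $L$ span a space of dimension at most one, then by
ampleness they have a curve of common zeros. Taking $Y$ to be a point,
we therefore get the following special case.

\bigbreak\noindent{\it Corollary.} Let $L$ be an ample line bundle on
a complex projective manifold $X$ of dimension $n$. If $|L|$ has only
finitely many base points, then $K_X+mL$ is very ample for
$m\geq n+2$.

\bigbreak We recall only the part of the history which is needed to
place these statements. Quadratic bounds for freeness and for the
separation of distinct points are in [Angehrn-Siu 1995], and linear
bounds are in [Han 2026]. A proof of the freeness conjecture has been
announced in [OpenAI 2026a]. None of these results is used below. For
the separation of tangent vectors, the general effective theorems,
starting with [Demailly 1993], need $2K_X$ in place of $K_X$. The very
ampleness conjecture is known for curves, for surfaces [Reider 1988],
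and for special manifolds such as abelian varieties, toric manifolds,
and projective bundles over curves (see [Dao 2026]). For an arbitrary
manifold it is known when $L$ has no base point, by
Castelnuovo-Mumford regularity [Lazarsfeld 2004, \S1.8]. For such $L$
there are also proofs by Frobenius, in [Smith 1997] for freeness and
in [Keeler 2008] for very ampleness. The regularity argument needs a
finite morphism to projective space, and it stops at the first base
point. One base point is already enough for the Seshadri constants of
$L$ to be arbitrarily small and for the first free multiple of $L$ to
be arbitrarily large (6.1).

\medbreak The new ingredient is the genus inequality (2.1). For a
one-dimensional fiber of a projective morphism from a smooth variety
$X$ it says that
$$
2p_a(B)-2\leq K_X\cdot B
$$
for every closed subscheme $B$ supported on the fiber. When $X$ is a
surface this is the classical inequality $B^2\leq0$. In higher
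dimension $B$ has no self-intersection number, and its nonreduced
structure can vary in continuous families. We show that the inequality
holds nevertheless. It is exactly the numerical hypothesis required by
the curve embedding theorem of [Catanese-Franciosi-Hulek-Reid 1999].
That paper, where the hypothesis is checked for curves on surfaces by
the Hodge index theorem, is the earlier work closest to ours.

\medbreak The order of the argument is as follows. In \S1 we compute
the Euler characteristic of the Frobenius pullback of a sheaf
supported on a curve. In \S2 we bound the same number from below by a
filtration with monomials, and the comparison gives the genus
inequality. In \S3 we recall how duality turns such an inequality into
the separation of finite subschemes of a curve. In \S4 the sections so
obtained are extended to $X$. In \S5 an induction on the length
completes the proof, and we list some consequences. In \S6 two
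examples explain the hypotheses, and we say what is left open.

\bigbreak\noindent{\it Notations.} The field $k$ is algebraically
closed, and a variety is an integral separated scheme of finite type
over $k$. Line bundles are written additively when no other sheaf is
involved. The ideal sheaf of a closed subscheme $Z$ is
${\mathcal I}_Z$, the Euler characteristic is $\chi$, and
$p_a(B)=1-\chi({\mathcal O}_B)$. A line bundle $M$ on $X$ {\it
separates} a finite subscheme $\xi$ supported on $f^{-1}(y)$ if
$(f_*M)_y\to\Gamma(\xi,M|_\xi)$ is surjective. This condition does not
change when $Y$ is replaced by a neighborhood of $y$.

\bigbreak

\bigbreak\noindent{\bf \S1. Technique of Frobenius Pullback for
Sheaves Supported on Curves}

\bigbreak Iterated Frobenius pullback isolates the top Chern character
in the theorem of Riemann-Roch. The use of this fact to prove
inequalities comes from local intersection theory ([Peskine-Szpiro
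1973], [Dutta 1983], [Roberts 1987]). We need only the case of a
one-dimensional support, where the formula follows directly from
duality.

\bigbreak\noindent(1.1) {\it Degrees on a Sheaf.} Let ${\mathcal G}$
be a coherent sheaf whose support is proper over $k$ and of dimension
at most one. For an integral curve $\Gamma$ let
$\lambda_\Gamma({\mathcal G})$ be the length of the stalk of
${\mathcal G}$ at the generic point of $\Gamma$. For a line bundle $M$
put
$$
M\cdot{\mathcal G}=\sum_\Gamma\lambda_\Gamma({\mathcal G})\,
\deg\left(M|_\Gamma\right),
$$
where $\Gamma$ runs over the curves in the support, and write
$M\cdot B$ for $M\cdot{\mathcal O}_B$. For a locally free sheaf $E$ of
rank $\rho$ we have
$$
\chi({\mathcal G}\otimes E)=\rho\,\chi({\mathcal G})
+(\det E)\cdot{\mathcal G}.\leqno{(1.1.1)}
$$
Indeed, both sides are additive in ${\mathcal G}$ and agree when the
support is finite. It therefore suffices to treat the direct image of
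a line bundle on the normalization of an integral curve, and this case
is the theorem of Riemann-Roch. In particular,
$$
\chi({\mathcal G}\otimes E)+\chi({\mathcal G}\otimes E^\vee)
=2\rho\,\chi({\mathcal G}).\leqno{(1.1.2)}
$$

\bigbreak\noindent(1.2) {\it Standard Properties of Frobenius.} Let
$X$ be a smooth variety of dimension $n$ in characteristic $p>0$. Let
$q$ be a power of $p$, and let $\varphi:X\to X$ be the iterate of the
absolute Frobenius morphism which raises functions to the $q$-th
power. It is finite and flat, and $\varphi_*{\mathcal O}_X$ is locally
free of rank $q^n$. For an ideal sheaf ${\mathcal I}$ we have
$\varphi^*({\mathcal O}_X/{\mathcal I})
={\mathcal O}_X/{\mathcal I}^{[q]}$, where ${\mathcal I}^{[q]}$ is
generated by the $q$-th powers of the local sections of
${\mathcal I}$. Duality for the finite morphism $\varphi$ gives
$$
(\varphi_*{\mathcal O}_X)^\vee\cong
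\varphi_*{\mathcal O}_X\left((1-q)K_X\right).\leqno{(1.2.1)}
$$
Since $k$ is perfect, $\varphi_*$ preserves the dimensions of
cohomology groups.

\bigbreak\noindent(1.3) {\it Lemma.} In the situation of (1.2), let
${\mathcal G}$ be a sheaf on $X$ as in (1.1). Then
$$
\lambda_\Gamma(\varphi^*{\mathcal G})
=q^{n-1}\lambda_\Gamma({\mathcal G})\leqno{(1.3.1)}
$$
for every integral curve $\Gamma$, and
$$
2\chi(\varphi^*{\mathcal G})=2q^n\chi({\mathcal G})
+q^{n-1}(q-1)\,K_X\cdot{\mathcal G}.\leqno{(1.3.2)}
$$

\medbreak\noindent{\it Proof.} The local ring $(R,{\mathfrak m})$ of
$X$ at the generic point of $\Gamma$ is regular of dimension $n-1$, so
that $R/{\mathfrak m}^{[q]}$ has length $q^{n-1}$. Since $\varphi^*$
is exact, (1.3.1) follows from a composition series.

\medbreak For any line bundle $M$, the projection formula, (1.1.1),
and (1.3.1) give
$$
\chi({\mathcal G}\otimes\varphi_*M)
=\chi(\varphi^*{\mathcal G}\otimes M)
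=\chi(\varphi^*{\mathcal G})+q^{n-1}M\cdot{\mathcal G}.
$$
We add the two equations for $M={\mathcal O}_X$ and $M=(1-q)K_X$. By
(1.2.1) and (1.1.2) the sum of the left-hand sides is
$2q^n\chi({\mathcal G})$. This proves (1.3.2). Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S2. A Genus Inequality for Nonreduced Curves}

\bigbreak\noindent(2.1) {\it Theorem (Genus Inequality).} Let $X$ be a
smooth variety over $k$, of any characteristic. Let $L_1,\dots,L_r$ be
line bundles on $X$ and let $s_i\in\Gamma(X,L_i)$. Assume that the
common zero scheme $C$ of $s_1,\dots,s_r$ is projective of dimension
at most one, and that $L_i\cdot\Gamma\geq0$ for every $i$ and every
integral curve $\Gamma\subset C$. Then every closed subscheme
$B\subset C$ satisfies
$$
2\chi({\mathcal O}_B)+(K_X+L_1+\cdots+L_r)\cdot B\geq0.
\leqno{(2.1.1)}
$$

\bigbreak\noindent(2.2) {\it Remark on the Meaning of the Inequality.}
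Let $n=\dim X$. There is no restriction on $r$. For a fiber of a
morphism all the $L_i$ are trivial, and the number of equations does
not appear in (2.1.1).

\medbreak When $r=n-1$, the curve $C$ is a complete intersection, its
dualizing sheaf $\omega_C$ is the restriction of
$K_X+L_1+\cdots+L_r$, and (2.1.1) reads
$2p_a(B)-2\leq\omega_C\cdot B$, with equality for $B=C$. If $\omega_C$
is numerically a multiple of a polarization of $C$, this says that
${\mathcal O}_C$ is semistable for that polarization. If $C$ is
reduced and $B$ is a union of components, the inequality is
elementary, because its left-hand side is the length of the
intersection of $B$ with the union of the other components. The
content of the theorem is in the nonreduced case. For complete
intersections in projective space of characteristic zero, it can also
be deduced from the Eisenbud-Green-Harris conjecture, a proof of which
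is announced in [OpenAI 2026b].

\bigbreak\noindent(2.3) {\it Sketch of the Idea.} The Frobenius
thickening of $B$ is built from layers indexed by the monomials
$s_1^{\alpha_1}\cdots s_r^{\alpha_r}$ with $0\leq\alpha_i<q$. Each
layer is the structure sheaf of a subscheme of $C$, twisted by
$-\sum\alpha_iL_i$. The layers can only shrink when an exponent grows.
On average, therefore, each exponent is at most $\frac{q-1}{2}$. This
factor one half matches the one in front of $K_X$ in the formula for
$\chi(\varphi^*{\mathcal G})$, and it makes the result sharp.

\bigbreak\noindent(2.4) {\it Beginning of the Proof and the Filtration
by Monomials.} Assume first that $k$ has characteristic $p>0$. Let $q$
be a power of $p$ and let $B_q$ be the subscheme of $X$ defined by
${\mathcal I}_B^{[q]}$. Since $B\subset C$, each $s_i^q$ vanishes on
$B_q$.

\medbreak Order the $r$-tuples $\alpha$ of nonnegative integers by
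total degree, and lexicographically within each degree. This order is
compatible with addition. Let $e_i$ be the $i$-th unit vector. Put
$L_\alpha=\sum\alpha_iL_i$ and regard $s^\alpha=\prod s_i^{\alpha_i}$
as a homomorphism ${\mathcal O}_X(-L_\alpha)\to{\mathcal O}_{B_q}$.
Let ${\mathcal J}_\alpha$ be the ideal of ${\mathcal O}_{B_q}$
generated by the $s^\beta$ with $\beta\geq\alpha$, and let
${\mathcal J}_\alpha^+$ be the ideal generated by those with
$\beta>\alpha$. These ideals form a finite decreasing filtration of
${\mathcal O}_{B_q}$.

\medbreak The quotient ${\mathcal J}_\alpha/{\mathcal J}_\alpha^+$ is
generated by $s^\alpha$. It is annihilated by every $s_i$, because
$\alpha+e_i>\alpha$. Hence
$$
{\mathcal J}_\alpha/{\mathcal J}_\alpha^+\cong
{\mathcal O}_{Z_\alpha}(-L_\alpha)\leqno{(2.4.1)}
$$
for a closed subscheme $Z_\alpha\subset C$. Locally the ideal of
$Z_\alpha$ consists of the functions $u$ with
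$us^\alpha\in{\mathcal J}_\alpha^+$. For such a function we have
$us^{\alpha+e_i}\in s_i{\mathcal J}_\alpha^+\subset
{\mathcal J}_{\alpha+e_i}^+$. Thus
$$
Z_{\alpha+e_i}\subset Z_\alpha.\leqno{(2.4.2)}
$$
Moreover, $Z_\alpha$ is empty as soon as some $\alpha_i\geq q$. By
(1.3.1), for every integral curve $\Gamma\subset C$,
$$
\sum_\alpha\lambda_\Gamma({\mathcal O}_{Z_\alpha})
=q^{n-1}\lambda_\Gamma({\mathcal O}_B).\leqno{(2.4.3)}
$$
Finally, (2.4.1) and (1.1.1) give
$$
\chi({\mathcal O}_{B_q})=\sum_\alpha\chi({\mathcal O}_{Z_\alpha})
-\sum_\alpha L_\alpha\cdot Z_\alpha.\leqno{(2.4.4)}
$$

\bigbreak\noindent(2.5) {\it Estimate of the Two Sums.} Put
$g=\dim H^1(C,{\mathcal O}_C)$ and
$b=\sum_\Gamma\lambda_\Gamma({\mathcal O}_B)$. These numbers do not
depend on $q$. Since $\dim C\leq1$, the functor $H^1(C,\cdot)$ is
right exact, so that $\chi({\mathcal O}_{Z_\alpha})\geq-g$ for every
$\alpha$. If $Z_\alpha$ is finite, then
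$\chi({\mathcal O}_{Z_\alpha})\geq0$. By (2.4.3), at most $bq^{n-1}$
of the $Z_\alpha$ are not finite. Therefore
$$
\sum_\alpha\chi({\mathcal O}_{Z_\alpha})\geq-gbq^{n-1}.
\leqno{(2.5.1)}
$$

\medbreak For the second sum we use Chebyshev's inequality in the
form
$$
\sum_{j=0}^{q-1}jc_j\leq\frac{q-1}{2}\sum_{j=0}^{q-1}c_j
\qquad{\rm for\ \ }c_0\geq c_1\geq\cdots\geq c_{q-1},
$$
which one sees by pairing $j$ with $q-1-j$. Fix $\Gamma$, an index
$i$, and all the coordinates of $\alpha$ except $\alpha_i$. By (2.4.2)
the numbers $\lambda_\Gamma({\mathcal O}_{Z_\alpha})$ do not increase
with $\alpha_i$. We apply the inequality to them, sum over the other
coordinates, and use (2.4.3) to get
$$
\sum_\alpha\alpha_i\,\lambda_\Gamma({\mathcal O}_{Z_\alpha})
\leq\frac{q-1}{2}\,q^{n-1}\lambda_\Gamma({\mathcal O}_B).
$$
Multiplying by the nonnegative number $L_i\cdot\Gamma$ and summing
over $i$ and $\Gamma$, we obtain
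$$
\sum_\alpha L_\alpha\cdot Z_\alpha
\leq\frac{q-1}{2}\,q^{n-1}(L_1+\cdots+L_r)\cdot B.\leqno{(2.5.2)}
$$

\bigbreak\noindent(2.6) {\it Comparison with the Exact Formula.} We
insert (2.5.1) and (2.5.2) into (2.4.4), evaluate
$\chi({\mathcal O}_{B_q})$ by (1.3.2), and divide by $q^{n-1}$. The
result is
$$
2q\,\chi({\mathcal O}_B)+(q-1)(K_X+L_1+\cdots+L_r)\cdot B\geq-2gb.
$$
Dividing by $q$ and letting $q\to\infty$ proves (2.1.1) in positive
characteristic.

\bigbreak\noindent(2.7) {\it Passage to Characteristic Zero.} Now let
$k$ have characteristic zero, and let $\Gamma_1,\dots,\Gamma_c$ be the
integral curves in $C$. Choose a finitely generated subring
$R\subset k$ over which $X$, the $L_i$, the $s_i$, and the subschemes
$B$ and $\Gamma_\nu$ of $C$ are defined. After inverting one nonzero
element of $R$ we may assume the following [EGA, IV, \S\S8--9].
\begin{itemize}
\item[(i)] The model of $X$ is smooth and separated over $R$, and the
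models of $C$, $B$, and the $\Gamma_\nu$ are flat and projective over
$R$.
\item[(ii)] The models of $X$ and of the $\Gamma_\nu$ have
geometrically integral fibers.
\item[(iii)] In every fiber of the model of $C$, the complement of the
$\Gamma_\nu$ is finite.
\end{itemize}
The Euler characteristic of a line bundle is constant in a flat
projective family over $R$. By (1.1.1), the numbers
$\chi({\mathcal O}_B)$, $K_X\cdot B$, $L_i\cdot B$, and
$L_i\cdot\Gamma_\nu$ are thus the same in all geometric fibers. A
geometric fiber over a closed point of ${\rm Spec}\,R$ has positive
characteristic and satisfies the hypotheses of (2.1). The inequality
(2.1.1) holds there by (2.6), and hence it holds over $k$. This
completes the proof of Theorem (2.1). Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S3. Reduction of Separation on a Curve to the
Genus Inequality}

\bigbreak The next lemma and its proof are taken from Theorem 1.1 of
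[Catanese-Franciosi-Hulek-Reid 1999]. We include the argument because
we need the conclusion as a vanishing statement, and for schemes which
may have embedded points.

\bigbreak\noindent(3.1) {\it Lemma (Catanese-Franciosi-Hulek-Reid).}
Let $C$ be a projective scheme of dimension at most one, $M$ a line
bundle on $C$, and $\xi\subset C$ a finite subscheme, possibly empty,
of length at most $\ell$. Assume that
$$
2\chi({\mathcal O}_B)+M\cdot B>\ell\leqno{(3.1.1)}
$$
for every one-dimensional closed subscheme $B\subset C$. Then
$H^1(C,{\mathcal I}_\xi\otimes M)=0$. Consequently $H^1(C,M)=0$, and
$\Gamma(C,M)\to\Gamma(\xi,M|_\xi)$ is surjective.

\medbreak\noindent{\it Proof.} We may assume that $\dim C=1$. The
dualizing sheaf $\omega_C$ satisfies
${\rm Hom}({\mathcal G},\omega_C)=H^1(C,{\mathcal G})^\vee$ for every
coherent ${\mathcal G}$. In particular it has no nonzero subsheaf with
finite support. If the lemma fails, there is a nonzero homomorphism
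$\psi:{\mathcal I}_\xi\otimes M\to\omega_C$.

\medbreak Write its kernel as ${\mathcal K}\otimes M$, where
${\mathcal K}\subset{\mathcal I}_\xi$ is an ideal of ${\mathcal O}_C$.
Let ${\mathcal K}'/{\mathcal K}$ be the largest subsheaf of
${\mathcal O}_C/{\mathcal K}$ with finite support, and let $B$ be
defined by ${\mathcal K}'$. The sheaf
${\mathcal I}_\xi/{\mathcal K}$ embeds in $\omega_C\otimes M^{-1}$, so
that ${\mathcal K}'\cap{\mathcal I}_\xi={\mathcal K}$. Thus the image
${\mathcal Q}$ of $\psi$ is isomorphic to
${\mathcal I}_\xi{\mathcal O}_B\otimes M$. It follows that $B$ is
nonempty, that ${\mathcal Q}$ and ${\mathcal O}_B$ have the same
generic lengths, and that
$$
\chi({\mathcal Q})\geq\chi({\mathcal O}_B)+M\cdot B-\ell.
$$
Being an ${\mathcal O}_B$-module, ${\mathcal Q}$ is contained in
${\mathcal H}om({\mathcal O}_B,\omega_C)=\omega_B$.

\medbreak By construction $B$ has no embedded or isolated points, and
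so it is a Cohen-Macaulay curve. Serre duality gives
$\chi(\omega_B\otimes H)=-\chi(H^{-1})$ for every line bundle $H$ on
$B$. Hence $\chi(\omega_B)=-\chi({\mathcal O}_B)$ and
$H\cdot\omega_B=H\cdot B=H\cdot{\mathcal Q}$. Taking $H$ ample, we see
that $\omega_B/{\mathcal Q}$ has finite support. Therefore
$\chi({\mathcal Q})\leq-\chi({\mathcal O}_B)$, which contradicts
(3.1.1). Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S4. Extension of Sections from a Curve}

\bigbreak\noindent(4.1) {\it The Two Vanishing Theorems to Be Used.}
Let $Y$ be an affine variety.
\begin{itemize}
\item[(i)] If $Z\to Y$ is projective with fibers of dimension at most
one, then $H^i(Z,{\mathcal G})=0$ for $i\geq2$ and every coherent
${\mathcal G}$ [EGA, III, 4.2.2].
\item[(ii)] If $k$ has characteristic zero, $X$ is smooth over $k$,
$X\to Y$ is projective, and $A$ is ample on $X$, then
$H^i(X,K_X+A)=0$ for $i\geq1$. This is the relative form of Kodaira's
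theorem [Kawamata-Matsuda-Matsuki 1987, \S1-2].
\end{itemize}
The use of (ii) is the only reason for the restriction on the
characteristic in part (b) of the Main Theorem.

\bigbreak\noindent(4.2) {\it Proposition.} Let $f$, $X$, $y$, $F$, and
$L$ be as in the first two sentences of the Main Theorem. Let
$s_1,\dots,s_r\in(f_*L)_y$ have common zero scheme $Z$, where $Z=X$ if
$r=0$. Assume that $\dim(Z\cap F)\leq1$, and that $k$ has
characteristic zero if $r>0$. Let $\ell\geq0$, and let $A$ be a line
bundle on $X$ which is ample on $F$ and satisfies
$A\cdot\Gamma\geq\ell+1$ for every integral curve
$\Gamma\subset Z\cap F$. Put
$$
M=K_X+rL+A.
$$
Then $\left(R^1f_*(M|_Z)\right)_y=0$, and $M$ separates every
subscheme $\xi\subset Z$ of length at most $\ell$ which is supported
on $F$.

\medbreak\noindent{\it Proof.} After shrinking $Y$ we may assume that
$Y$ is affine, that the $s_i$ are defined on $X$, that $L$ and $A$ are
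ample on $X$ [EGA, III, 4.7.1], and that all fibers of $Z\to Y$ have
dimension at most one. Let ${\mathfrak q}$ be a power of the maximal
ideal of $y$ whose pullback vanishes on $\xi$, and let $t_1,\dots,t_a$
generate ${\mathfrak q}$. Let $C$ be the common zero scheme in $X$ of
$$
s_1,\dots,s_r,\ f^*t_1,\dots,f^*t_a.
$$
It is projective over $k$, has dimension at most one, and contains
$\xi$.

\medbreak\noindent{\it From $\xi$ to $C$.} We apply Theorem (2.1) to
these $r$ sections of $L$ and $a$ sections of the trivial bundle. For
every one-dimensional closed subscheme $B\subset C$ it gives
$$
2\chi({\mathcal O}_B)+M\cdot B\geq A\cdot B\geq\ell+1.
$$
By Lemma (3.1), $H^1(C,M)=0$ and $\Gamma(C,M)\to\Gamma(\xi,M|_\xi)$ is
surjective.

\medbreak\noindent{\it From $C$ to $Z$.} By (4.1)(i) the functor
$H^1(Z,\cdot)$ is right exact. We apply it to the presentation
${\mathcal O}_Z^{\oplus a}\to{\mathcal O}_Z\to{\mathcal O}_C\to0$
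tensored with $M$ and get
$$
H^1(Z,M)\big/{\mathfrak q}H^1(Z,M)=H^1(C,M)=0.
$$
By Nakayama's lemma the localization $H^1(Z,M)_y$ is zero, which is
the first assertion. The sheaf ${\mathfrak q}{\mathcal O}_Z\otimes M$
is a quotient of $(M|_Z)^{\oplus a}$, so that
$H^1(Z,{\mathfrak q}{\mathcal O}_Z\otimes M)_y=0$ as well. Hence
$\Gamma(Z,M)_y\to\Gamma(C,M)$ is surjective. If $r=0$, the proof is
finished.

\medbreak\noindent{\it From $Z$ to $X$.} Let $r>0$, and let
${\mathcal K}_\bullet$ be the Koszul complex of $s_1,\dots,s_r$
tensored with $M$. It need not be exact. As in
[Gruson-Lazarsfeld-Peskine 1983], this does no harm, because its
homology sheaves ${\mathcal H}_j$ are ${\mathcal O}_Z$-modules and so
have no cohomology in degree $\geq2$. The term ${\mathcal K}_j$ is a
direct sum of copies of $K_X+(r-j)L+A$, and by (4.1)(ii) it has no
cohomology in degree $\geq1$. Let
${\mathcal B}_j\subset{\mathcal Z}_j\subset{\mathcal K}_j$ be the
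boundaries and the cycles. For $1\leq j\leq r$, the exact sequences
$$
0\to{\mathcal B}_j\to{\mathcal Z}_j\to{\mathcal H}_j\to0,\qquad
0\to{\mathcal Z}_j\to{\mathcal K}_j\to{\mathcal B}_{j-1}\to0
$$
show that $H^{j+1}(X,{\mathcal B}_j)=0$ implies
$H^{j+1}(X,{\mathcal Z}_j)=0$ and then $H^j(X,{\mathcal B}_{j-1})=0$.
Starting from ${\mathcal B}_r=0$, we arrive at
$H^1(X,{\mathcal B}_0)=0$. Since
${\mathcal B}_0={\mathcal I}_Z\otimes M$, the map
$\Gamma(X,M)\to\Gamma(Z,M)$ is surjective. Q.E.D.

\bigbreak

\bigbreak\noindent{\bf \S5. Induction on the Length and Proof of the
Main Theorem}

\bigbreak A given finite subscheme need not lie on a curve cut out by
sections of $L$. When it does not, one of these sections splits it
into two shorter subschemes. This is the familiar dichotomy in the
lemma of Alexander and Bauer (see [Catanese-Franciosi-Hulek-Reid 1999,
\S4]). We prove a statement slightly more general than the Main
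Theorem.

\bigbreak\noindent(5.1) {\it Theorem.} Under the hypotheses of the
Main Theorem, let $A$ be a line bundle on $X$ which is ample on $F$
and satisfies $A\cdot\Gamma\geq2$ for every integral curve
$\Gamma\subset F$. Then for $\ell\geq1$ the line bundle
$$
M=K_X+(d+\ell-2)L+A
$$
separates every subscheme $\xi\subset X$ of length at most $\ell$
which is supported on $F$.

\medbreak\noindent{\it Proof.} We use induction on $\ell$, for all $A$
simultaneously. We may assume that $\xi$ is nonempty. Fix a point $x$
of its support.

\medbreak We first choose $s_1,\dots,s_{d-1}\in(f_*L)_y$, all
vanishing at $x$, whose common zero scheme $Z$ meets $F$ in dimension
at most one. If $d=1$, there is nothing to choose and $Z=X$. Otherwise
condition (b) holds. Let $V$ be the image of $(f_*L)_y$ in
$\Gamma(F,L)$, and let $V_x\subset V$ be the subspace of sections
vanishing at $x$. Its codimension is at most one, so that by (b) it
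does not vanish identically on any integral surface in $F$. A general
element of $V_x$ therefore cuts every component of dimension $\geq2$
of any given closed subset of $F$ in a set of smaller dimension. We
choose $d-1$ such elements successively and lift them to $(f_*L)_y$.

\medbreak\noindent{\it Case 1. Every $s_i$ vanishes on the scheme
$\xi$.} This is always the case when $\ell=1$ or $d=1$. We have
$\xi\subset Z$ and $M=K_X+(d-1)L+A'$, where $A'=A+(\ell-1)L$ is ample
on $F$ and has degree at least $\ell+1$ on every curve in $F$.
Proposition (4.2) with $r=d-1$ shows that $M$ separates $\xi$.

\medbreak\noindent{\it Case 2. Some $s=s_i$ does not vanish on the
scheme $\xi$.} Let $\xi''\subset\xi$ be defined by $s$, and let
$\xi'\subset\xi$ be defined by the annihilator of $s|_\xi$.
Multiplication by $s$ gives an exact sequence
$$
0\to(M-L)|_{\xi'}\to M|_\xi\to M|_{\xi''}\to0.
$$
The scheme $\xi'$ is nonempty by assumption, and $\xi''$ contains $x$.
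Both therefore have length at most $\ell-1$. The induction hypothesis
for $A$ shows that $M-L$ separates $\xi'$, and the induction
hypothesis for $A+L$ shows that $M$ separates $\xi''$. Given a section
of $M|_\xi$, we first match it on $\xi''$ by an element of $(f_*M)_y$.
We then remove the difference by adding $s$ times an element of
$\left(f_*(M-L)\right)_y$. Q.E.D.

\bigbreak\noindent(5.2) {\it Proof of the Main Theorem.} For
$m\geq d+\ell$ we take $A=(m-d-\ell+2)L$ in (5.1) and get the
statement on separation. For $m\geq d+2$, finitely many generators of
$\left(f_*(K_X+mL)\right)_y$ then have no common zero on $F$ and
separate all subschemes of length two of the scheme $F$. Over a
neighborhood of $y$ they define a morphism to ${\mathbb P}^N\times Y$
which is a closed immersion on the fiber over $y$. By [EGA, III,
4.6.7] it is a closed immersion over a smaller neighborhood of $y$.
Q.E.D.

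\bigbreak\noindent(5.3) {\it Corollary (One-Dimensional Fibers).} Let
$f:X\to Y$ be a projective morphism of varieties with fibers of
dimension at most one, in any characteristic, with $X$ smooth. Let $A$
be an $f$-ample line bundle. Then $R^1f_*(K_X+A)=0$. If $A$ has degree
at least $2$ on every curve contracted by $f$, then $K_X+A$ is
$f$-free. If these degrees are at least $3$, then $K_X+A$ is $f$-very
ample. In particular, if $K_X$ is $f$-ample, then $3K_X$ is $f$-free
and $4K_X$ is $f$-very ample.

\medbreak\noindent{\it Proof.} The assertions are local on $Y$ and are
clear near a finite fiber. Near a one-dimensional fiber we apply (4.2)
with $r=0$ and $\ell=0,1,2$, and conclude as in (5.2). Q.E.D.

\bigbreak\noindent(5.4) {\it Corollary (A Multiple with Finite Base
Locus).} Let $L$ be an ample line bundle on a complex projective
manifold $X$ of dimension $n$. If $|cL|$ has finitely many base points
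for a positive integer $c$, then $K_X+mL$ is very ample for
$m\geq nc+2$.

\medbreak\noindent{\it Proof.} Apply (5.1) with $\ell=2$, with $cL$ in
place of $L$, and with $A=(m-nc)L$. Q.E.D.

\bigbreak Condition (b) also allows some base loci of positive
dimension, as in the following statement.

\bigbreak\noindent(5.5) {\it Corollary (Threefolds of Picard Number
One).} Let $X$ be a smooth complex projective threefold whose group of
divisors modulo numerical equivalence is generated by an ample line
bundle $H$ with $\dim\Gamma(X,H)\geq3$. Then $K_X+mL$ is very ample
for every ample $L$ and every $m\geq5$.

\medbreak\noindent{\it Proof.} Every member of $|H|$ is integral, so
that an integral surface is contained in at most one member. Hence $H$
satisfies condition (b). Apply (5.1) with $\ell=2$, with $H$ in place
of $L$, and with $A=mL-3H$, which is numerically equivalent to $jH$
for some $j\geq2$. Q.E.D.

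\bigbreak

\bigbreak\noindent{\bf \S6. Remarks on the Hypotheses and on the
Remaining Case}

\bigbreak\noindent(6.1) {\it Difference Between One Base Point and
None.} Let $n\geq2$, let $1<a<b$ be coprime integers, and consider the
complex hypersurface
$$
X=\left\{x_1^{ab}+\cdots+x_n^{ab}+u^b+v^a=0\right\}
\subset{\mathbb P}(1,\dots,1,a,b).
$$
Its affine cone is smooth outside the origin, and ${\mathbb C}^*$ acts
freely there. Thus $X$ is smooth and $L={\mathcal O}_X(1)$ is an ample
line bundle. For $0<c<a$ the base locus of $|cL|$ is the single point
$x_1=\cdots=x_n=0$. Fix a line through the origin in the cone
$\sum x_i^{ab}=0$. The points of $X$ for which $(x_1,\dots,x_n)$ lies
on this line form the curve $u^b+v^a=0$ in ${\mathbb P}(1,a,b)$. This
curve has degree one with respect to $L$ and multiplicity $a$ at
$u=v=0$, so the Seshadri constant of $L$ at that point is at most
$1/a$. Finiteness of the base locus therefore gives no bound for the
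first free multiple of $L$ and no lower bound for its Seshadri
constants.

\bigbreak\noindent(6.2) {\it Failure of the Genus Inequality for
General Gorenstein Curves.} Duality and Kodaira vanishing on a curve
$C$ do not by themselves imply $2p_a(B)-2\leq\omega_C\cdot B$. Let
$R'=k[x_1,x_2,x_3]/(x_1,x_2,x_3)^4$, whose Hilbert function is
$(1,3,6,10)$. Let $R$ be the trivial extension of $R'$ by its dual,
graded so that the socle has degree $4$. This is the Gorenstein
algebra of [Stanley 1978], with Hilbert function $(1,13,12,13,1)$. Put
$C={\rm Proj}\,R[u,v]$ and $B={\rm Proj}\,R'[u,v]\subset C$. Then
$\omega_C={\mathcal O}_C(2)$ and $H^1(C,\omega_C(j))=0$ for $j>0$. The
direct image of ${\mathcal O}_B$ on ${\mathbb P}^1$ is
$$
{\mathcal O}\oplus{\mathcal O}(-1)^{\oplus3}\oplus
{\mathcal O}(-2)^{\oplus6}\oplus{\mathcal O}(-3)^{\oplus10}.
$$
Hence $2p_a(B)-2=50$, whereas $\omega_C\cdot B=40$. In Theorem (2.1)
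such a curve is excluded by the equations of $C$ in a smooth ambient
variety, on which Frobenius is flat.

\bigbreak\noindent(6.3) {\it The Remaining Case.} In positive
characteristic, part (a) of the Main Theorem cannot be extended to
$d=2$ with any constant in place of $d+2$. For every $m$,
[Gu-Zhang-Zhang 2022] gives a smooth projective surface with an ample
line bundle $L$ for which $K_X+mL$ has a base point.

\medbreak In characteristic zero, our proof needs condition (b) in
order to reach a curve through every point. If the sections of $L$
which vanish at $x$ all vanish on a surface, they do not cut out a
curve, and Theorem (2.1) does not apply. We do not know how to treat
this case. The Main Theorem shows that a counterexample to Fujita's
very ampleness conjecture, if there is one, must contain a surface
which lies in the base locus of $|L|$ or is contracted to a point by
the rational map defined by $|L|$.

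\bigbreak\noindent{\it References}

\medbreak\noindent[Angehrn-Siu 1995] U. Angehrn and Y.-T. Siu,
Effective freeness and point separation for adjoint bundles. {\it
Invent. Math.} {\bf 122} (1995), 291--308.

\medbreak\noindent[Catanese-Franciosi-Hulek-Reid 1999] F. Catanese, M.
Franciosi, K. Hulek, and M. Reid, Embeddings of curves and surfaces.
{\it Nagoya Math. J.} {\bf 154} (1999), 185--220.

\medbreak\noindent[Dao 2026] K. Dao, Fujita's very ampleness
conjecture for ${\mathbb P}^{n-1}$-bundles over curves.
arXiv:2611.09532.

\medbreak\noindent[Demailly 1993] J.-P. Demailly, A numerical
criterion for very ample line bundles. {\it J. Differential Geom.}
{\bf 37} (1993), 323--374.

\medbreak\noindent[Dutta 1983] S. P. Dutta, Frobenius and
multiplicities. {\it J. Algebra} {\bf 85} (1983), 424--448.

\medbreak\noindent[EGA] A. Grothendieck, \'El\'ements de g\'eom\'etrie
alg\'ebrique III (premi\`ere partie) and IV (troisi\`eme partie). {\it
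Publ. Math. IH\'ES} {\bf 11} (1961) and {\bf 28} (1966).

\medbreak\noindent[Fujita 1987] T. Fujita, On polarized manifolds
whose adjoint bundles are not semipositive. In: {\it Algebraic
Geometry, Sendai, 1985}, Adv. Stud. Pure Math. {\bf 10} (1987),
167--178.

\medbreak\noindent[Gruson-Lazarsfeld-Peskine 1983] L. Gruson, R.
Lazarsfeld, and C. Peskine, On a theorem of Castelnuovo, and the
equations defining space curves. {\it Invent. Math.} {\bf 72} (1983),
491--506.

\medbreak\noindent[Gu-Zhang-Zhang 2022] Y. Gu, L. Zhang, and Y. Zhang,
Counterexamples to Fujita's conjecture on surfaces in positive
characteristic. {\it Adv. Math.} {\bf 400} (2022), 108271.

\medbreak\noindent[Han 2026] J. Han, A linear bound for Fujita's
freeness conjecture. arXiv:2609.01574.

\medbreak\noindent[Kawamata-Matsuda-Matsuki 1987] Y. Kawamata, K.
Matsuda, and K. Matsuki, Introduction to the minimal model problem.
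In: {\it Algebraic Geometry, Sendai, 1985}, Adv. Stud. Pure Math.
{\bf 10} (1987), 283--360.

\medbreak\noindent[Keeler 2008] D. S. Keeler, Fujita's conjecture and
Frobenius amplitude. {\it Amer. J. Math.} {\bf 130} (2008),
1327--1336.

\medbreak\noindent[Lazarsfeld 2004] R. Lazarsfeld, {\it Positivity in
Algebraic Geometry I, II}. Springer-Verlag 2004.

\medbreak\noindent[OpenAI 2026a] OpenAI, Fujita's freeness conjecture.
Preprint 2026, github.com/openai/math.

\medbreak\noindent[OpenAI 2026b] OpenAI, The Artinian lex-plus-powers
Betti theorem. Preprint 2026, github.com/openai/math.

\medbreak\noindent[Peskine-Szpiro 1973] C. Peskine and L. Szpiro,
Dimension projective finie et cohomologie locale. {\it Publ. Math.
IH\'ES} {\bf 42} (1973), 47--119.

\medbreak\noindent[Reider 1988] I. Reider, Vector bundles of rank 2
and linear systems on algebraic surfaces. {\it Ann. of Math.}
{\bf 127} (1988), 309--316.

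\medbreak\noindent[Roberts 1987] P. Roberts, Le th\'eor\`eme
d'intersection. {\it C. R. Acad. Sci. Paris S\'er. I Math.} {\bf 304}
(1987), 177--180.

\medbreak\noindent[Smith 1997] K. E. Smith, Fujita's freeness
conjecture in terms of local cohomology. {\it J. Algebraic Geom.}
{\bf 6} (1997), 417--429.

\medbreak\noindent[Stanley 1978] R. P. Stanley, Hilbert functions of
graded algebras. {\it Adv. Math.} {\bf 28} (1978), 57--83.

\end{document}
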